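# Analysis of the no-slip inviscid limit for generic forces and application to a fully-discrete approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Navier–Stokes and $p$-Navier–Stokes equations with the no-slip condition in a bounded Lipschitz domain of dimension two or three, as the viscosity tends to zero. The main result is that the inviscid limit holds on any finite time interval for a residual set of forces in $L^q(0,T;L^2)$, $1\le q<\infty$. For these forces the Euler equations have exactly one admissible weak solution, all Leray–Hopf solutions converge to it strongly, and there is no anomalous dissipation. A divergence-free discontinuous Galerkin scheme converges to the same limit, without subsequences and without any relation between viscosity, mesh size and time step. In $C^2$ domains, a generic square integrable force also yields global strong solutions of the three-dimensional Navier–Stokes equations at arbitrarily small viscosities. The proofs rest on a density theorem: after an arbitrarily small change of the force, the Euler equations have a smooth solution on the whole time interval that vanishes near the boundary.

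## 1. Introduction

We are concerned with the behaviour, for small viscosity $\nu$, of the system
$$
\begin{aligned}
\partial_t v+[\nabla v]v-\nu\operatorname{div}S(Dv)+\nabla\pi&=f&&\text{in }I\times\Omega,\\
\operatorname{div}v&=0&&\text{in }I\times\Omega,\\
v&=0&&\text{on }I\times\partial\Omega,\\
v(0)&=v_0&&\text{in }\Omega,
\end{aligned}\tag{1.1}
$$
and of its numerical approximation. Here $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, is a bounded Lipschitz domain, $I=(0,T)$, and $Dv$ is the symmetric gradient. The model stress is $S(A)=(\delta_0+|A|)^{p-2}A$ with $\delta_0\ge0$ and $1<p<\infty$. The case $p=2$ gives the Navier–Stokes equations. For $\nu=0$, with impermeability in place of no-slip, one obtains the Euler equations.

Kaltenbach and Růžička [16] proved that discontinuous Galerkin (DG) Rothe–Galerkin approximations of (1.1) have a subsequence converging weakly to a weak solution, if $\nu>0$ is fixed and $p>\frac{3d+2}{d+2}$. Their compactness comes from the viscous term. It is lost at high Reynolds number, when the mesh does not resolve the viscous scales. Error estimates that are robust in $\nu$ are available for divergence-free methods (cf. [15, 24]), but they assume bounds on derivatives of the exact solution.

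In this regime it is not even known whether the exact solutions converge. By Kato's theorem [17], they converge to a smooth Euler flow if and only if the dissipation in a boundary strip of width $\nu$ tends to zero. This has been verified under symmetry (cf. [20]), and for short times if the data are analytic near the wall (cf. [18, 21, 23]). In general, boundary layers are unstable [14]. In three dimensions there are further difficulties in the interior. Forced flows can dissipate anomalously [6], and singularities for the Euler equations have been constructed in the recent preprints [2, 28].

It is therefore natural to ask what happens for typical data. Lions [19, Chapter 4] and Galeati [13] obtained well-posedness of the planar Euler equations for a residual set of initial velocities in $L^2$. In [13], convergence of viscous and Galerkin approximations is also proved, in domains without boundary. This approach needs a dense set of data with global smooth solutions, and it needs these solutions to be stable under the approximation. The first requirement is the obstacle for $d=3$. The second is the obstacle at a no-slip wall, already for $d=2$.

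The purpose of this paper is to remove both obstacles. Let $1\le q<\infty$, and let $v_0$ be smooth, solenoidal and compactly supported, for instance $v_0=0$. We prove the following for all $f$ in a residual subset of $L^q(I,L^2(\Omega)^d)$ (cf. Theorem 4.4).

* The Euler equations have exactly one weak solution satisfying the energy inequality. It satisfies the energy equality.
* As $\nu\to0$, all Leray–Hopf solutions of (1.1) converge to it in $L^\infty(I,L^2)$, and their dissipation tends to zero.
* The same is true for a fully-discrete DG scheme when $\nu,h,\tau\to0$ in an arbitrary manner.
* If $d=3$, $q\ge2$ and $\partial\Omega\in C^2$, the Navier–Stokes equations have a strong solution on all of $I$ for an open set of viscosities accumulating at zero.

The first three statements hold for every $p>1$. They also hold for a residual set of pairs $(v_0,f)$ with $v_0$ of finite energy. The last one should be compared with the generic solvability theorems of Fursikov [11] and Sohr and von Wahl [27]. These hold at a fixed viscosity, but in spaces of negative order or of lower spatial integrability. Forces that produce blow-up at a fixed viscosity are shown in [7] to be dense in $L^q(I,L^2)$ for $q<\frac43$. Our results do not decide the inviscid limit for a prescribed force, such as $f=0$, or regularity at a prescribed viscosity.

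The key is Theorem 3.7: the forces of smooth Euler flows with *compact support* in $\Omega$ are dense. We first construct a smooth flow with a Reynolds stress in the sense of [9]. The total energy of this stress starts small and changes only through the work of the flow. We then store that energy in one small packet of thin, very fast fluid layers. The packet runs around a small figure-eight, and its centrifugal force is passed to the surrounding fluid by the pressure. By moving and turning the figure-eight, we reproduce the stress on average.

Several ideas come from earlier work. Steering an ideal fluid by forces small in $L^1(I,L^2)$, using layers separated by vortex sheets, goes back to Shnirelman [25], who treated parallel flows in a channel. The description of fine layers as a multi-phase flow is due to Brenier [5]. Lemma 2.3 is a form of the relaxation used in control theory (cf. [1]). The category argument is that of [13, 19].

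Section 2 fixes the notation and provides two tools from functional analysis. Section 3 contains the proof of the density theorem. In Section 4 we introduce the DG scheme, prove that compactly supported flows are stable, and deduce the main result.

## 2. Preliminaries

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the product and norm of $L^2(\Omega)$, and $\|\cdot\|_{q,2}$ for the norm of $L^q(I,L^2(\Omega))$. Moreover, $\|z\|_{(k)}:=\sup_t\|z(t)\|_{C^k}$. The exponent $q\in[1,\infty)$ is fixed throughout.

Let $\mathcal V$ be the space of solenoidal fields in $C_c^\infty(\Omega)^d$, let $H$ be its closure in $L^2$, and let $P$ be the orthogonal projection onto $H$. We equip $V:=H\cap W^{1,2}(\Omega)^d$ with the $W^{1,2}$ product. Its elements are tangential on $\partial\Omega$ but need not vanish there. We use three standard facts.

* $V$ is dense in $H$ and compactly embedded in $L^4$, and $(u\otimes u,\nabla u)=0$ for $u\in V$.
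* Every element of $V$ is an $L^4$-limit of elements of $\mathcal V$ (cf. [12, Section III.2]).
* If $\varphi\in H$ and the distribution $D\varphi$ belongs to $L^2$, then $\varphi\in V$ and $\|\varphi\|_V\le c_K(\|\varphi\|+\|D\varphi\|)$ (Korn's inequality, cf. [8, Section 6.15]).

We set
$$
\mathcal U:=\{U\in C_c^\infty([0,T]\times\Omega)^d\mid\operatorname{div}U=0\},\qquad \mathcal E(U):=\partial_tU+[\nabla U]U .
$$
Of the stress we only require that $S$ is a continuous map of the symmetric matrices into themselves and that, for some $p\in(1,\infty)$ and $c_0,c_1>0$,
$$
S(A):A\ge c_0|A|^p-c_1,\qquad |S(A)|\le c_1(1+|A|^{p-1}).\tag{2.1}
$$

**Definition 2.1** (Admissible solution). Let $\nu\ge0$, $v_0\in H$ and $f\in L^1(I,L^2)$. Let $v\colon[0,T]\to H$ be weakly continuous, with $v\in L^p(I,W^{1,p}_0)$ if $\nu>0$. We call $v$ an *admissible solution* if, for all $t\in[0,T]$ and $U\in\mathcal U$,
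$$
(v(t),U(t))-(v_0,U(0))=\int_0^t(v,\partial_tU)+(v\otimes v-\nu S(Dv),DU)+(f,U)\,ds,\tag{2.2}
$$
$$
\tfrac12\|v(t)\|^2+\nu\int_0^t(S(Dv),Dv)\,ds\le\tfrac12\|v_0\|^2+\int_0^t(f,v)\,ds.\tag{2.3}
$$
For $\nu=0$ the terms containing $S$ are omitted. For $\nu>0$ these are the Leray–Hopf solutions of (1.1).

The first tool writes a force that is small in $V^*$ as the divergence of a small, compactly supported stress.

**Lemma 2.2** (Stress representation). *Let $r\in L^2(\Omega)^d$ and $\delta>0$ satisfy $\|r\|_{V^*}\le\delta$. Then there is a symmetric $E\in C_c^\infty(\Omega)^{d\times d}$ with $\|E\|\le c_K\delta$ and $\|P(r+\operatorname{div}E)\|\le2c_K\delta$.*

*Proof.* Suppose not. By separation of convex sets, there is $\varphi\in H$ with $\|\varphi\|=1$ such that $(r+\operatorname{div}E,\varphi)\ge2c_K\delta$ for all symmetric $E\in C_c^\infty$ with $\|E\|\le c_K\delta$. Hence $D\varphi\in L^2$, so that $\varphi\in V$. Taking the infimum over $E$ gives
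$$
2c_K\delta\le(r,\varphi)-c_K\delta\|D\varphi\|\le c_K\delta,
$$
a contradiction. ∎

The second tool allows us to replace a stress by a rapidly oscillating one with the same time average.

**Lemma 2.3** (Averaging). *Let $u\in\mathcal U$ and $R_n,R\in C_c^\infty([0,T]\times\Omega)^{d\times d}$. Assume that $\sup_n\|R_n\|_{(2)}<\infty$ and that $R_n\to R$ in the sense of distributions. For every $\varepsilon>0$ there is an orthogonal projection $\Pi$ of $L^2$ onto a finite-dimensional subspace of $\mathcal V$ such that*
$$
z_n(t):=-\int_0^t\Pi\operatorname{div}(R_n-R)\,ds
$$
*satisfies $\|z_n\|_{(k)}\to0$ for every $k$ and, for large $n$,*
$$
\big\|P\big(\mathcal E(u+z_n)+\operatorname{div}R_n-\mathcal E(u)-\operatorname{div}R\big)\big\|_{q,2}\le\varepsilon .
$$

*Proof.* The fields $P\operatorname{div}(R_n-R)(t)$ lie in a compact subset of $H$. We can therefore choose $\Pi$ such that $\|(P-\Pi)\operatorname{div}(R_n-R)\|_{q,2}\le\varepsilon/2$ for all $n$. The finitely many coefficients of $z_n$ are uniformly Lipschitz in $t$ and tend to zero pointwise, hence uniformly. Finally, $\mathcal E(u+z_n)-\mathcal E(u)-\partial_tz_n\to0$ uniformly. ∎

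## 3. Density of forces with smooth, compactly supported solutions

Until the proof of Theorem 3.7 we work with the following data.

**Assumption 3.1.** Let $v_0\in\mathcal V$, $0<t_1<T/3$ and $f\in C((-\infty,T],L^2)$, with $f(t)=[\nabla v_0]v_0$ for $t\le3t_1$. Let $B_0\Subset\Omega\setminus\operatorname{supp}v_0$ be an open ball.

### 3.1. Reynolds stresses with a closed energy balance

We call $(v,R)$ a *balanced pair* if $v\in\mathcal U$, if $R=\sum_{i=1}^mr_i\,\omega_i\otimes\omega_i$ with constant unit vectors $\omega_i$ and $0\le r_i\in C_c^\infty([0,T]\times\Omega)$, and if
$$
K:=\frac12\int_\Omega\operatorname{tr}R\,dx>0,\qquad \dot K=-(R,Dv)\quad\text{on }[0,T].\tag{3.1}
$$

**Lemma 3.2.** *For every $\delta>0$ there is a Lipschitz map $u$ from $(-\infty,T]$ into a finite-dimensional subspace of $\mathcal V$ such that $u(t)=v_0$ for $t\le3t_1$ and*
$$
\int_0^T\|\mathcal E(u)-f\|_{V^*}\,dt\le\delta,\qquad \tfrac12\|u(t)\|^2\le\tfrac12\|v_0\|^2+\int_0^t(f,u)\,ds+\delta\quad\text{for all }t\le T .
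$$

*Proof.* Let $(w_k)$ be an orthonormal basis of $H$ that is also an orthogonal basis of $V$. Let $P_N$ be the projection onto the span of its first $N$ elements. For $\nu>0$, let $u_N$ solve the Galerkin system
$$
(\partial_tu_N,\varphi)+\nu(u_N,\varphi)_V=\langle\Phi_N,\varphi\rangle:=(f,\varphi)+(u_N\otimes u_N,\nabla\varphi),\qquad\varphi\in P_NH,
$$
on $[3t_1,T]$, with $u_N(3t_1)=P_Nv_0$.

The energy identity bounds $u_N$ in $L^\infty(H)$ and $\sqrt\nu\,u_N$ in $L^2(V)$, independently of $N$ and $\nu$. For fixed $\nu$, it follows that $\partial_tu_N$ is bounded in $L^{4/3}(V^*)$. By the Aubin–Lions lemma, a subsequence of $(u_N)$ converges in $L^2(L^4)$. Along it, $\Phi_N$ converges in $L^1(V^*)$.

For $\varphi\in V$ we have
$$
(\partial_tu_N,\varphi)-\langle\Phi_N,\varphi\rangle=-\langle\Phi_N,\varphi-P_N\varphi\rangle-\nu(u_N,\varphi)_V .
$$
In $L^1(V^*)$, the first functional on the right tends to zero, and the second is at most $C\sqrt\nu$.

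Write $u_N=\sum_{k\le N}c_kw_k$. For $t\ge3t_1$ put
$$
u(t):=v_0+\sum_{k\le N}\big(c_k(t)-c_k(3t_1)\big)\tilde w_k,\qquad\tilde w_k\in\mathcal V .
$$
Choose first $\nu$ small, then $N$ large, and then $\tilde w_k$ close to $w_k$ in $L^4$. Since $P_Nv_0\to v_0$ in $V$, the difference $u-u_N$ and its time derivative become arbitrarily small in $L^\infty(L^4)$. Moreover, $u_N$ is bounded in $L^2(L^4)$ for fixed $\nu$. This gives the first estimate. The second follows from the energy identity for $u_N$ and from $([\nabla v_0]v_0,v_0)=0$. ∎

**Proposition 3.3** (Existence of balanced pairs). *For every $\varepsilon>0$ there is a balanced pair with $K(0)=\varepsilon$ and*
$$
\sup_t\|P(\mathcal E(v)+\operatorname{div}R-f)\|\le\varepsilon .
$$
*Moreover, $v(t)=v_0$ for $t\le 2t_1$, and $\operatorname{supp}R\cap\{t\le2t_1\}\subset[0,2t_1]\times B_0$.*

*Proof.* Let $\delta\in(0,1)$. The constants $C$ below depend only on $\Omega$, $T$, $v_0$ and $f$.

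*1. Mollification in time.* Choose $t_*>0$ such that $\|f(t)-f(t')\|\le\delta$ for $|t-t'|\le t_*$. A bar denotes convolution in time with a smooth probability density supported in $(0,t_*)$. Apply Lemma 3.2 with a parameter at most $\delta$, and so small that $r:=\mathcal E(u)-f$ satisfies $\sup_t\|\bar r\|_{V^*}\le\delta$. The energy inequality gives $\|u(t)\|\le C$. Put
$$
v:=\bar u\in\mathcal U,\qquad R^+:=\overline{u\otimes u}-v\otimes v\ge0 .
$$
Then $\mathcal E(v)+\operatorname{div}R^+=\bar f+\bar r$. Furthermore,
$$
\tfrac12\|v(t)\|^2+\tfrac12\int_\Omega\operatorname{tr}R^+(t)\,dx=\tfrac12\overline{\|u\|^2}(t)\le\tfrac12\|v_0\|^2+\int_0^t(f,v)\,ds+C\delta .\tag{3.2}
$$
For $t\le3t_1$ we have $v=v_0$, $R^+=0$ and $\bar r=0$.

*2. Removal of the residual.* Take a smooth partition of unity on $[0,T]$ such that $\bar r$ varies by at most $\delta$ in $L^2$ on each support. Apply Lemma 2.2 at one time in each support, choosing the zero stress if the support meets $[0,3t_1]$. Gluing gives a symmetric $E\in C_c^\infty([0,T]\times\Omega)^{d\times d}$ that vanishes for $t\le3t_1$ and satisfies
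$$
\|E(t)\|\le C\delta,\qquad\big\|P\big(\mathcal E(v)+\operatorname{div}(R^++E)-f\big)(t)\big\|\le C\delta .\tag{3.3}
$$
Define $K(t):=\varepsilon-\int_0^t(R^++E,Dv)\,ds$. Testing the residual in (3.3) with $v$ and using (3.2), we find
$$
K(t)\ge\varepsilon+\tfrac12\int_\Omega\operatorname{tr}R^+(t)\,dx-C\delta .\tag{3.4}
$$

*3. Positivity.* The field $R_*:=R^++E+(|E|^2+\delta^2)^{1/2}\,\mathrm{Id}$ takes values in a compact set of positive definite matrices. On such a set, matrices can be written as combinations of finitely many fixed tensors $\omega_i\otimes\omega_i$, with non-negative coefficients that depend smoothly on the matrix (Nash [22]).

Let $\chi\in C_c^\infty((2t_1,T]\times\Omega)$ satisfy $0\le\chi\le1$ and $\chi=1$ on the supports of $R^+$ and $E$. By (3.3) and (3.4),
$$
k:=K-\tfrac12\int_\Omega\chi\operatorname{tr}R_*\,dx\ge\varepsilon-C\delta,
$$
which is positive for small $\delta$. Take $0\le\psi\in C_c^\infty(B_0)$ with $\int\psi=2/d$, and put $R:=\chi R_*+k\psi\,\mathrm{Id}$.

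Then $\frac12\int\operatorname{tr}R=K$. The difference $R-R^+-E$ is a scalar multiple of the identity, so it contributes neither to $P\operatorname{div}R$ nor to $(R,Dv)$. All assertions follow for small $\delta$. ∎

### 3.2. Two-phase flows

The next lemma realizes two interpenetrating fluids as a single smooth flow of thin alternating layers. A difference of accelerations normal to the layers is carried by the pressure.

**Lemma 3.4** (Layers). *Let $\bar u\in\mathcal U$ and $\alpha\in C_c^\infty([0,T]\times\Omega)$ with $0\le\alpha\le\frac12$. Let a vector field $u_2$ and scalars $\varphi,\pi$ be smooth near $\operatorname{supp}\alpha$, with $\nabla\varphi\ne0$ and*
$$
\partial_t\alpha+\operatorname{div}(\alpha u_2)=0,\qquad\partial_t\varphi+\bar u\cdot\nabla\varphi=\partial_t\varphi+u_2\cdot\nabla\varphi=0 .\tag{3.5}
$$
*Put $j:=(u_2-\bar u)/(1-\alpha)$ and $u_1:=\bar u-\alpha j$. Then for every $\varepsilon>0$ there is $w\in\mathcal U$, supported in $\operatorname{supp}\alpha$, such that $\|w(t)\|^2\le\int\alpha|j|^2\,dx+\varepsilon$ for all $t$ and*
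$$
\big\|P\big(\mathcal E(\bar u+w)-\mathcal E(\bar u)-\operatorname{div}(\alpha(1-\alpha)j\otimes j)\big)\big\|_{q,2}\le\big\|\sqrt\alpha\,\big(\mathcal E(u_2)-\mathcal E(u_1)-\pi\nabla\varphi\big)\big\|_{q,2}+\varepsilon .
$$

*Proof.* Write $D_t:=\partial_t+\bar u\cdot\nabla$. By (3.5), we have $j\cdot\nabla\varphi=0$ and
$$
D_t\alpha+(1-2\alpha)\,j\cdot\nabla\alpha+\alpha(1-\alpha)\operatorname{div}j=0 .\tag{3.6}
$$

*1. The ansatz.* For small $\delta>0$, let $\rho$ be an even, $1$-periodic mollifier supported in $[-\delta,\delta]+\mathbb Z$, with $0\le\rho\le C/\delta$. Set $\Theta(\theta):=\int_{-1/2}^\theta\rho$ and
$$
g(\alpha,\theta):=\Theta(\theta+\tfrac\alpha2)-\Theta(\theta-\tfrac\alpha2)-\alpha,\qquad G(\alpha,\theta):=\int_0^\theta g(\alpha,\theta')\,d\theta' .
$$
Thus $g$ is the mollification of the periodic function $g_0:=\mathbf 1_{\{|\theta|<\alpha/2\}}-\alpha$. Both $g$ and $G$ are periodic in $\theta$ and vanish for $\alpha=0$. The function $g$ is even in $\theta$, and $G$ is odd.

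With $n:=\nabla\varphi/|\nabla\varphi|^2$, define
$$
w:=\lambda^{-1}\operatorname{div}\big(G(\alpha,\lambda\varphi)(j\otimes n-n\otimes j)\big)=g\,j+\lambda^{-1}w_c .
$$
Here $w_c:=\operatorname{div}_x(G(j\otimes n-n\otimes j))$ is computed at fixed $\theta$, and all functions of $\theta$ are evaluated at $\theta=\lambda\varphi$. Since the tensor is skew, we have $w\in\mathcal U$ and $w_c\cdot\nabla\varphi=-\operatorname{div}_x(Gj)$.

Let $\rho_\pm:=\rho(\theta\mp\frac\alpha2)$. Then $\partial_\alpha g=\frac12(\rho_++\rho_-)-1$ and $\partial_\theta g=\rho_--\rho_+$. The chain rule gives
$$
\mathcal E(\bar u+w)=J(g)+(\rho_+\Gamma_++\rho_-\Gamma_-)\,j+O(\lambda^{-1}),\tag{3.7}
$$
where
$$
\begin{aligned}
J(g)&:=\mathcal E(\bar u)+g\,(D_tj+[\nabla\bar u]j)+g^2[\nabla j]j-(D_t\alpha+g\,j\cdot\nabla\alpha)\,j,\\
\Gamma_\pm&:=\tfrac12D_t\alpha+(\tfrac12g\pm\partial_\alpha G)\,j\cdot\nabla\alpha\pm G\operatorname{div}j .
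\end{aligned}
$$

*2. The interface terms.* Since $\Theta(\theta)+\Theta(-\theta)=1$,
$$
\tfrac12g+\partial_\alpha G=\Theta(\theta+\tfrac\alpha2)-\tfrac12-\tfrac\alpha2-\theta .
$$
Let $|\theta-\frac\alpha2|\le\delta$. Then this expression is bounded, and it equals $\frac12-\alpha+O(\delta)$ if $\alpha\ge2\delta$. Also $G=\frac12\alpha(1-\alpha)+O(\delta)$. By (3.6), therefore,
$$
|\Gamma_+|\le C\delta+C|\nabla\alpha|\,\mathbf 1_{\{\alpha<2\delta\}}\quad\text{on }\operatorname{supp}\rho_+ .
$$
As $\alpha$ is smooth, non-negative and compactly supported, $|\nabla\alpha|^2\le C\alpha$. Hence
$$
\int_\Omega\int_0^1|\rho_+\Gamma_+|^2\,d\theta\,dx\le C\delta+C\,|\{0<\alpha(t)<2\delta\}| .
$$
The right side is bounded and tends to zero with $\delta$ for every $t$. By parity, the same holds for $\rho_-\Gamma_-$.

*3. The bulk terms.* As $\delta\to0$, we have $J(g)\to J(g_0)$ boundedly and almost everywhere. Since $u_2=\bar u+(1-\alpha)j$, we have $J(1-\alpha)=\mathcal E(u_2)$ and $J(-\alpha)=\mathcal E(u_1)$. Thus
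$$
J(g_0)=\alpha\,\mathcal E(u_2)+(1-\alpha)\,\mathcal E(u_1)+g_0\big(\mathcal E(u_2)-\mathcal E(u_1)\big).
$$
The pairs $(\alpha,u_2)$ and $(1-\alpha,u_1)$ both satisfy the continuity equation. The first two terms therefore add up to $\mathcal E(\bar u)+\operatorname{div}(\alpha(1-\alpha)j\otimes j)$.

From (3.7) we subtract the gradient $\nabla(\lambda^{-1}G\pi)=g\,\pi\nabla\varphi+O(\lambda^{-1})$. Let $F(t,x,\theta)$ be smooth, periodic in $\theta$ and supported over $\operatorname{supp}\alpha$. Because $\nabla\varphi\neq0$,
$$
\int_\Omega|F(t,x,\lambda\varphi)|^2\,dx\to\int_\Omega\int_0^1|F|^2\,d\theta\,dx\qquad(\lambda\to\infty),
$$
uniformly in $t$. Finally, $\int_0^1g^2\,d\theta\le\int_0^1g_0^2\,d\theta\le\alpha$. Both assertions follow by choosing first $\delta$ small and then $\lambda$ large. ∎

### 3.3. A fast packet on a closed loop

We regard $\mathbb R^2$ as the horizontal plane in $\mathbb R^d$. For $d=2$, all third components below are to be omitted.

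A *loop* is a smooth closed curve $\gamma_0$ in $\mathbb R^2$, parametrized by arc length $\zeta$, whose rotation index is zero. It may intersect itself. We write $\langle\cdot\rangle$ for the mean over one period, put $r_0:=\max|\gamma_0|$, and define the matrix-valued measure
$$
M:=2\,\big\langle\gamma_0'\otimes\gamma_0'\ \delta_{\gamma_0}\big\rangle .
$$
For $Q\in SO(d)$, the rotated measure is $M_Q:=Q\,M(Q^\top\cdot)\,Q^\top$. We use the same notation for tensor fields.

Let $v\in\mathcal U$ and $K_0>0$ be fixed. For a time-dependent matrix-valued measure $\Sigma$ we set
$$
K[\Sigma](t):=K_0\exp\Big(-\int_0^t(\Sigma,Dv)\,ds\Big).\tag{3.8}
$$

**Proposition 3.5** (Packet). *Let $\gamma_0$ be a loop and $Q\in C^\infty([0,T],SO(d))$. There are*

* *tensor fields $M^s\in C_c^\infty(\{|x|<2r_0\})$, $0<s\le s_0$, depending only on $\gamma_0$, with $M^s\overset*\rightharpoonup M$ as $s\to0$;*
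* *a constant $C_0$, depending on $\gamma_0,v,K_0$ but not on $Q$;*
* *a constant $C_1$, depending on $\gamma_0,v,K_0$ and $Q$;*

*with the following property. Let $X\in C^\infty([0,T],\Omega)$ satisfy $\operatorname{dist}(X,\partial\Omega)>2r_0$, and put $K:=K[M_Q(\cdot-X)]$. Let $z\in\mathcal U$ with $\|z\|_{(2)}\le1$, let $s\le s_0$, and let $\varepsilon>0$. Then there are $\tilde z,w\in\mathcal U$ such that*
$$
\|\tilde z\|_{(2)}\le\varepsilon,\qquad\|w(t)\|^2\le2K(t)+\varepsilon,\qquad\operatorname{supp}w(t)\subset\{|x-X(t)|<2r_0\},
$$
$$
\big\|P\big(\mathcal E(v+z+\tilde z+w)-\mathcal E(v+z)-K\operatorname{div}M^s_Q(\cdot-X)\big)\big\|_{q,2}\le C_0\|z\|_{(0)}+C_1s+\varepsilon .
$$

It is essential that $C_0$ and $C_1$ do not depend on $s$, $z$ or the path $X$.

*Proof.* The packet will have speed of order $c$ and volume $c^{-2}$, where $c\to\infty$. We write $F=\mathcal O(c^k)$ if
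$$
|\partial_t^i\nabla^lF|\le C_{il}\,c^{k+i}\quad\text{for all }i,l\ge0,
$$
with constants that may depend on everything except $c$. The constants $C_0$ and $C_1$ may grow from line to line, but keep the stated dependence. We extend all data smoothly to a slightly larger time interval.

Put $a:=\sqrt{2K}$ and $A(t):=\int_0^ta$. By (3.8), $a$ is bounded above and below in terms of $v$ and $K_0$.

We work in the rotating frame $\hat x=Q^\top x$, with the skew matrix $B:=Q^\top\dot Q$. A velocity field $u$ is seen there as $\hat u(t,\hat x):=Q^\top u(t,Q\hat x)-B\hat x$. Transport and continuity equations keep their form, and
$$
Q^\top\mathcal E(u)=\mathcal E(\hat u)+2B\hat u+(\dot B+B^2)\hat x .\tag{3.9}
$$
Let $Y:=Q^\top X$, with horizontal part $Y_h$ and height $Y_3$. The proof has five steps.

*1. The track.* Put $\tilde Y:=Y_h\circ A^{-1}$. The curve $\zeta\mapsto\gamma_0(\zeta)+\tilde Y(\zeta/c)$ has speed
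$$
1+c^{-1}\gamma_0'(\zeta)\cdot\tilde Y'(\zeta/c)+O(c^{-2}).
$$
Integration by parts shows that its arc length is $\zeta+O(c^{-1})$ on the relevant range, which has length $O(c)$. Its arc length parametrization $\gamma$ therefore satisfies
$$
\gamma(\zeta)=\gamma_0(\zeta)+\tilde Y(\zeta/c)+O(c^{-1})\quad\text{in every }C^k .\tag{3.10}
$$

Write $\gamma'=\mathsf t=(\cos\vartheta,\sin\vartheta)$, $\mathsf n=(-\sin\vartheta,\cos\vartheta)$ and $\kappa=\vartheta'$. The rotation index of $\gamma_0$ is zero, so its tangent angle is periodic. We choose $\vartheta$ within $O(c^{-1})$ of that angle. In particular, $\vartheta$ is bounded independently of $c$.

To the point $\gamma(\zeta)+y\,\mathsf n(\zeta)$ we assign the coordinates $\xi:=\zeta-y\vartheta(\zeta)$ and $y$. Near each parameter value this is a chart, whose size depends only on $\gamma_0$ when $c$ is large. In such a chart $\mathsf t,\mathsf n,\vartheta$ are time-independent functions of $\hat x$, and
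$$
\nabla\xi=\mathsf t-\vartheta\mathsf n,\quad\nabla y=\mathsf n,\quad\partial_\xi\hat x=\mathsf t,\quad\partial_y\hat x=\mathsf n+\vartheta\mathsf t,\quad\partial_\xi\mathsf t=\kappa_y\mathsf n,\tag{3.11}
$$
where $\kappa_y:=\kappa/(1-y\kappa)$. In particular, the chart preserves area.

*2. The centre of the packet.* Define the $\zeta$-periodic functions
$$
F_1(t,\zeta):=\gamma_0''(\zeta)\cdot\hat v\big(t,Y(t)+\gamma_0(\zeta)\big),\qquad F_3(t,\zeta):=-2\,e_3\cdot B(t)\gamma_0'(\zeta).
$$
Clearly $\langle F_3\rangle=0$. Integration by parts in $\zeta$, the skewness of $B$ and (3.8) give
$$
\langle F_1\rangle=-\tfrac12\big(M_Q(\cdot-X),Dv\big)=\dot a/a .
$$
This is where the energy balance enters. Choose smooth periodic $\tilde F_i$ with $\partial_\zeta^2\tilde F_i=F_i-\langle F_i\rangle$, and set
$$
\sigma_1:=cA+\frac{\tilde F_1(t,cA)}{ca},\qquad\sigma_3:=Y_3+\frac{\tilde F_3(t,cA)}{ca}.
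$$
Then
$$
\dot\sigma_1=ca+\mathcal O(1),\qquad\dot\sigma_3=\mathcal O(1),\qquad\ddot\sigma_i=ca\,F_i(t,cA)+\mathcal O(1),\quad i=1,3 .\tag{3.12}
$$

We use the moving coordinates $\eta:=(\xi-\sigma_1,\ y,\ \hat x_3-\sigma_3)$ on $\{|\eta|\le3s_0\}$, where $s_0$ is small in terms of $\gamma_0$. We write $\partial_i:=\partial/\partial\eta_i$. This change of variables and its inverse are $\mathcal O(1)$, so the classes $\mathcal O(c^k)$ are the same in both sets of coordinates.

*3. The mean stress.* Fix a smooth probability density $\chi$ supported in $\{|\eta|<s\}$, and put
$$
R_c:=a^2\chi(\eta)\,Q\mathsf t\otimes Q\mathsf t=\mathcal O(1).
$$
Let $m(\sigma,\cdot)$ be the field $\chi(\xi-\sigma,y,\hat x_3)\,\mathsf t\otimes\mathsf t$, formed with the chart of the unperturbed loop $\gamma_0$ at the parameter $\sigma$. It is periodic in $\sigma$, and we define $M^s:=2\langle m\rangle$. Since the chart preserves area, $M^s\overset*\rightharpoonup M$ as $s\to0$.

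By (3.10),
$$
R_c=2K\,Q\,m(cA,\hat x-Y)\,Q^\top+O(c^{-1}).
$$
Hence $R_c\to K M_Q^s(\cdot-X)$ in the sense of distributions. Lemma 2.3 yields $\tilde z=\tilde z_c$ with $\|\tilde z\|_{(k)}\to0$ for all $k$ and $\partial_t\tilde z=\mathcal O(1)$, such that $\bar u:=v+z+\tilde z$ satisfies
$$
\big\|P\big(\mathcal E(\bar u)+\operatorname{div}R_c-\mathcal E(v+z)-K\operatorname{div}M_Q^s(\cdot-X)\big)\big\|_{q,2}\le\varepsilon/2\tag{3.13}
$$
for large $c$.

Let $W$ be the field $\bar u$ seen in the rotating frame. Then $\|W\|_{(2)}\le C_1$. Both $W$ and its time derivative at fixed $\hat x$ are $\mathcal O(1)$.

*4. The layers.* From now on, $\partial_t$ is taken at fixed $\eta$. Transport by $W$ is the operator
$$
\partial_t-\dot\sigma_1\partial_1+b\cdot\nabla_\eta,\qquad b:=(W\cdot\nabla\xi,\ W\cdot\mathsf n,\ W_3-\dot\sigma_3)=\mathcal O(1).
$$
Since $\mathsf n$ is stationary, the last statement of Step 3 gives
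$$
(\partial_t-\dot\sigma_1\partial_1)b_2=\mathcal O(1).\tag{3.14}
$$

Divide the transport operator by $\dot\sigma_1$ and use $\sigma_1$ as the time variable. It becomes $\partial_{\sigma_1}-\partial_1$ plus a perturbation of size $O(c^{-1})$ in every $C^k$. For large $c$, the method of characteristics therefore gives a function $\varphi$ on $\{|\eta|\le2s\}$ that is transported by $W$ and equals $\eta_2$ on $\{\eta_1=0\}$.

By (3.12) and (3.14), the function $\eta_2+\eta_1b_2/\dot\sigma_1$ solves the divided equation up to $\mathcal O(c^{-2})$. It has the same values on $\{\eta_1=0\}$, and the characteristics have bounded length. Hence
$$
\varphi=\eta_2+\frac{\eta_1b_2}{\dot\sigma_1}+\mathcal O(c^{-2}).\tag{3.15}
$$

Let $\hat u_2$ be the velocity field that transports the labels $\Lambda:=(\eta_1,\varphi,\eta_3)$. Its material derivative is $\partial_t+\beta\partial_2$, where, by (3.14) and (3.15),
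$$
\beta:=-\frac{\partial_t\varphi}{\partial_2\varphi}=-\eta_1\partial_1b_2+\mathcal O(c^{-1}).
$$
Using (3.14) once more, we obtain
$$
|\beta|\le C_1s+O(c^{-1}),\qquad|(\partial_t+\beta\partial_2)\beta|\le C_1sc+O(1).\tag{3.16}
$$
By (3.11),
$$
\hat u_2=\dot\sigma_1\mathsf t+\dot\sigma_3e_3+\beta(\mathsf n+\vartheta\mathsf t).
$$

Put $\alpha:=c^{-2}\chi(\Lambda)\,\partial_2\varphi$. Since $\partial_2\varphi$ is the Jacobian of $\Lambda$, the equations (3.5) hold and $\int\alpha\,dx=c^{-2}$. In the notation of Lemma 3.4, we have $j=ca\,Q\mathsf t+\mathcal O(1)$ and $\alpha j=\mathcal O(c^{-1})$. Consequently,
$$
\alpha(1-\alpha)j\otimes j=R_c+\mathcal O(c^{-1}),\qquad\int\alpha|j|^2\,dx=2K+O(c^{-1}),\qquad\mathcal E(u_1)=O(1).\tag{3.17}
$$

*5. The acceleration.* By (3.9), (3.11) and (3.16),
$$
Q^\top\mathcal E(u_2)=\ddot\sigma_1\mathsf t+\dot\sigma_1^2\kappa_y\mathsf n+\ddot\sigma_3e_3+2\dot\sigma_1B\mathsf t
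$$
up to an error of size $C_1sc+O(1)$. By (3.15),
$$
\nabla\varphi=\mathsf n+\dot\sigma_1^{-1}\big(b_2(\mathsf t-\vartheta\mathsf n)+\eta_1\nabla b_2\big)+\mathcal O(c^{-2}).
$$
Thus $\mathsf n+\dot\sigma_1^{-1}b_2\mathsf t$ is a smooth multiple of $\nabla\varphi$, up to an error of size $C_1s/c+O(c^{-2})$.

We use this to eliminate $\mathsf n$, and note that $\mathsf t\cdot B\mathsf t=0$. We obtain a smooth function $\pi$ such that
$$
Q^\top\mathcal E(u_2)-\pi\nabla\varphi=\big(\ddot\sigma_1-\dot\sigma_1\kappa_y\,W\cdot\mathsf n\big)\mathsf t+\big(\ddot\sigma_3+2\dot\sigma_1\,e_3\cdot B\mathsf t\big)e_3,
$$
again up to $C_1sc+O(1)$. On $\{|\eta|\le2s\}$, (3.10) gives
$$
\begin{aligned}
|\kappa_y\,W\cdot\mathsf n-F_1(t,cA)|&\le C_0\|z+\tilde z\|_{(0)}+C_1s+O(c^{-1}),\\
|2\,e_3\cdot B\mathsf t+F_3(t,cA)|&\le C_1s+O(c^{-1}).
\end{aligned}
$$
By (3.12), the leading terms cancel in both brackets.

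We return to the fixed frame. Using $\int\alpha\,dx=c^{-2}$ and (3.17), we conclude that
$$
\big\|\sqrt\alpha\,\big(\mathcal E(u_2)-\mathcal E(u_1)-\pi\nabla\varphi\big)\big\|_{q,2}\le C_0\|z\|_{(0)}+C_1s+o(1)\qquad(c\to\infty).
$$
Fix $c$ large and take $w$ from Lemma 3.4. Together with (3.13) and (3.17), this proves the proposition. ∎

### 3.4. The density theorem

We now let the loop visit all the required directions and positions.

**Proposition 3.6** (Realization of balanced pairs). *Let $(v,R)$ be a balanced pair with $\operatorname{supp}R\cap\{t\le2t_1\}\subset[0,2t_1]\times B_0$. For every $\varepsilon>0$ there are $z,w\in\mathcal U$ such that*
$$
\big\|P\big(\mathcal E(v+z+w)-\mathcal E(v)-\operatorname{div}R\big)\big\|_{q,2}\le\varepsilon,\qquad\|z\|_{(1)}\le\varepsilon,\qquad\|w(t)\|^2\le2K(t)+\varepsilon,
$$
*and $\operatorname{supp}w(t)\subset B_0$ for $t\le t_1$.*

*Proof.* Take $K_0=K(0)$ in (3.8). Then (3.1) says that $K=K[R/K]$. We use repeatedly the following consequence of (3.8). If the masses of $\Sigma_n(t)$ are uniformly bounded and $\Sigma_n\to\Sigma$ in the sense of distributions, then $K[\Sigma_n]\to K[\Sigma]$ uniformly.

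Choose a ball $B_1\Subset B_0$ and a connected open set $\Omega_1$ with $B_1\subset\Omega_1\Subset\Omega$. We choose them such that all $r_i(t)$ are supported in $\Omega_1$, and in $B_1$ if $t\le2t_1$. It suffices to prove the assertion for small $\varepsilon$, with a fixed multiple of $\varepsilon$ on the right sides.

*1. Choice of the loop.* Add to each $r_i$ a small non-negative bump function supported in $B_1$, and normalize. This approximates $R/K$ in $\|\cdot\|_{(1)}$ by
$$
\sum_i2\lambda_i(t)\,\mu_i(t,x)\,\omega_i\otimes\omega_i .
$$
Here the $\lambda_i>0$ are smooth and sum to one, and the $\mu_i(t)$ are smooth probability densities with supports as above. Choose $Q_i\in SO(d)$ with $Q_ie_1=\omega_i$.

The figure-eight $\theta\mapsto\delta(\sin\theta,\delta\sin2\theta)$, parametrized by arc length, is a loop. Its measure $M$ tends to $2\,e_1\otimes e_1$ times the Dirac mass at the origin as $\delta\to0$. Put
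$$
\Sigma_1:=\sum_i\lambda_i\,\mu_i*M_{Q_i},\qquad K_1:=K[\Sigma_1],\qquad R_1:=K_1\Sigma_1 .
$$
We fix the bump function and $\delta$ so small that
$$
\|\operatorname{div}(R_1-R)\|_{q,2}\le\varepsilon,\qquad|K_1-K|\le\varepsilon,
$$
and that $2r_0$ is less than both $\operatorname{dist}(\Omega_1,\partial\Omega)$ and $\operatorname{dist}(B_1,\partial B_0)$. This fixes $C_0$.

*2. Choice of the rotation.* Divide $I$ into $n$ equal intervals. On each of them, let $(Q,\mu)$ equal $(Q_i,\mu_i)$ during a fraction of the time given by the mean of $\lambda_i$. Connect these states smoothly, by paths in $SO(d)$ and by convex combinations of the $\mu_i$, during a total time of at most $1/n$.

The fields $\mu*M_Q$ are bounded in $\|\cdot\|_{(2)}$ and tend to $\Sigma_1$ in the sense of distributions as $n\to\infty$. Put $K_2:=K[\mu*M_Q]$ and $R_2:=K_2\,\mu*M_Q$. For large $n$ we have $|K_2-K_1|\le\varepsilon$, and Lemma 2.3 gives $z_1\in\mathcal U$ with $(1+C_0)\|z_1\|_{(2)}\le\varepsilon$ and
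$$
\big\|P\big(\mathcal E(v+z_1)+\operatorname{div}R_2-\mathcal E(v)-\operatorname{div}R_1\big)\big\|_{q,2}\le\varepsilon .
$$
This fixes $Q$, and with it $C_1$.

*3. Choice of the packet size.* Put $R_3:=K_2\,\mu*M_Q^s$. Since $\mu$ is smooth, we can fix $s$ so small that $C_1s\le\varepsilon$ and $\|\operatorname{div}(R_3-R_2)\|_{q,2}\le\varepsilon$.

*4. Choice of the path.* There are smooth paths $X_n$ in $\Omega_1$, lying in $B_1$ for $t\le t_1$, with
$$
\delta_{X_n(t)}\,dt\overset*\rightharpoonup\mu\,dx\,dt .
$$
To construct them, approximate $\mu$ on short time intervals by convex combinations of Dirac masses. Let the path rest at each point for the corresponding fraction of the time, and let it move between the points in a negligible time.

Then $K[M_Q(\cdot-X_n)]\to K_2$ uniformly. The fields
$$
R_4:=K[M_Q(\cdot-X_n)]\;M_Q^s(\cdot-X_n)
$$
are bounded in $\|\cdot\|_{(2)}$, as $s$ is fixed, and tend to $R_3$ in the sense of distributions. Fix $X=X_n$ with $n$ large. Then $|K[M_Q(\cdot-X)]-K_2|\le\varepsilon$, and Lemma 2.3 gives $z_2\in\mathcal U$ with $(1+C_0)\|z_2\|_{(2)}\le\varepsilon$ and
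$$
\big\|P\big(\mathcal E(v+z_1+z_2)+\operatorname{div}R_4-\mathcal E(v+z_1)-\operatorname{div}R_3\big)\big\|_{q,2}\le\varepsilon .
$$

Finally, apply Proposition 3.5 with $z_1+z_2$ in place of $z$. Put $z:=z_1+z_2+\tilde z$ and add the errors. ∎

**Theorem 3.7** (Density). *Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain and let $1\le q<\infty$. For all $v_0\in\mathcal V$, $f\in L^q(I,L^2(\Omega)^d)$ and $\varepsilon>0$ there is $U\in\mathcal U$ with*
$$
U(0)=v_0,\qquad\|P(\mathcal E(U)-f)\|_{q,2}\le\varepsilon .
$$

*Proof.* The forces that satisfy Assumption 3.1 for some $t_1$ are dense, so we may suppose that it holds. Let $\varepsilon<1$. The constants $C$ below do not depend on $\varepsilon$.

Propositions 3.3 and 3.6 give $\tilde U=v+z+w\in\mathcal U$ with $\|P(\mathcal E(\tilde U)-f)\|_{q,2}\le C\varepsilon$. It remains to correct the initial value.

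On $[0,t_1]$ we have $v=v_0$, and $R$ is supported where $v_0$ vanishes. Hence $K=\varepsilon$ there. On this interval, therefore, $\tilde U=v_0+Z$ with $Z:=z+w$ and $\|Z(t)\|\le C\sqrt\varepsilon$. The supports of $w$ and $v_0$ are disjoint, and $f=[\nabla v_0]v_0$. Thus
$$
\mathcal E(\tilde U)-f=\mathcal E(Z)+[\nabla z]v_0+[\nabla v_0]z,
$$
and $P\mathcal E(Z)$ has norm at most $C\varepsilon$ in $L^q(0,t_1;L^2)$.

Fix a smooth function $b\colon[0,t_1]\to[0,1]$ with $b(0)=0$ and $b=1$ near $t_1$. Put $\phi(t):=t_1-\int_t^{t_1}b$. Define $U:=v_0+b\,Z\circ\phi$ on $[0,t_1]$, and $U:=\tilde U$ afterwards. Then $U\in\mathcal U$ and $U(0)=v_0$. On $[0,t_1]$,
$$
\mathcal E(U)-f=\dot b\,Z\circ\phi+b^2\,\mathcal E(Z)\circ\phi+b\,\big([\nabla z]v_0+[\nabla v_0]z\big)\circ\phi .
$$
Since $b^{2q}\le\dot\phi$, the projection of the second term has norm at most $C\varepsilon$. Hence $\|P(\mathcal E(U)-f)\|_{q,2}\le C\sqrt\varepsilon$, which suffices. ∎

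## 4. Application

### 4.1. The DG scheme

Whenever we refer to the scheme, $\Omega$ is polyhedral and $\mathcal T_h$ is a shape regular, quasi-uniform family of simplicial meshes. The set of faces is $\Gamma_h$, and the set of interior faces is $\Gamma_h^i$. For a fixed degree $\ell\ge1$ let
$$
V_h:=\{z\in H\mid z\text{ is a polynomial of degree}\le\ell\text{ on each element}\}.
$$
This is the exactly solenoidal subspace of the DG space used in [16]. Its elements have continuous normal components. We use the DG norm
$$
\|z\|_h:=\|\nabla_hz\|_p+h^{1/p}\big\|h^{-1}[\![z]\!]\big\|_{p,\Gamma_h},
$$
where the jump on a boundary face is the trace.

On $V_h$, the convective form of Di Pietro and Ern [10] reduces to
$$
b_h(w,u,z):=([\nabla_hu]w,z)-\sum_{F\in\Gamma_h^i}\int_F(w\cdot n_F)\,[\![u]\!]\cdot\{z\}\,ds .
$$
Here $[\![u]\!]=u^+-u^-$, the normal $n_F$ points from $+$ to $-$, and $\{z\}$ is the average. Elementwise integration by parts gives $b_h(w,z,z)=0$.

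The discrete stress may be any family of continuous operators $S_h\colon V_h\to V_h^*$ such that, for every $\epsilon>0$ and with constants independent of $h$,
$$
\langle S_hw,w\rangle\ge c_0\|w\|_h^p-c_1,\qquad|\langle S_hw,z\rangle|\le\epsilon\|w\|_h^p+c_\epsilon(1+\|z\|_h^p).\tag{4.1}
$$
For stresses with $(p,\delta)$-structure, these properties are proved in [16, Section 4] for the local DG operator, and for the symmetric interior penalty operator with a sufficiently large penalty.

**Algorithm 4.1.** Let $\nu\ge0$, $\tau=T/N$ and $t^k=k\tau$. Let $f^k$ be the mean of $f$ over $(t^{k-1},t^k)$, and let $v^0$ be the $L^2$-projection of $v_0$ onto $V_h$. For $k=1,\dots,N$, find $v^k\in V_h$ such that
$$
\tau^{-1}(v^k-v^{k-1},z)+b_h(v^k,v^k,z)+\nu\langle S_hv^k,z\rangle=(f^k,z)\quad\text{for all }z\in V_h .\tag{4.2}
$$

By (4.1) and Brouwer's theorem, iterates exist for all $\nu$, $h$ and $\tau$. We identify them with the function that equals $v^0$ at $t=0$ and $v^k$ on $(t^{k-1},t^k]$.

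### 4.2. Stability of compactly supported flows

**Definition 4.2** (Approximating sequence). Let $(v_0^n,f_n)\to(v_0,f)$ in $H\times L^1(I,L^2)$ and $0\le\nu_n\to0$. We call $(v_n)$ an *approximating sequence for* $(v_0,f)$ in each of the following two cases.

(a) $v_n$ is an admissible solution with viscosity $\nu_n$ and data $(v_0^n,f_n)$, for a fixed $S$ satisfying (2.1). We put $\mathcal D_n(t):=\nu_n\int_0^t(S(Dv_n),Dv_n)\,ds$.

(b) $v_n$ is given by Algorithm 4.1 with viscosity $\nu_n$, data $(v_0^n,f_n)$ and $h_n,\tau_n\to0$. We put $\mathcal D_n(t):=\nu_n\int_0^t\langle S_{h_n}v_n,v_n\rangle\,ds$.

For $U\in\mathcal U$ we set
$$
d_U(v_0,f):=\|v_0-U(0)\|+\|P(f-\mathcal E(U))\|_{1,2}.
$$
Since $U$ vanishes near the wall, it can be compared with no-slip flows without a boundary layer corrector.

**Proposition 4.3** (Stability). *For every $U\in\mathcal U$ there is $C_U\ge1$, depending only on $T$ and $\|\nabla U\|_\infty$, such that every approximating sequence for $(v_0,f)$ satisfies*
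$$
\limsup_{n\to\infty}\Big(\sup_{t\in[0,T]}\|v_n(t)-U(t)\|^2+|\mathcal D_n(T)|\Big)\le C_U^2\,d_U(v_0,f)^2 .
$$

*Proof.* Put $L:=1+\|\nabla U\|_\infty$ and $g_n:=\|P(f_n-\mathcal E(U))\|_{1,2}$. In both cases, $\mathcal D_n(t)\ge-C\nu_n$.

*ad (a).* Let $e:=v_n-U$. Subtracting (2.2) from (2.3) and using $([\nabla U]v_n,U)=0$, we obtain
$$
\tfrac12\|e(t)\|^2+\nu_n\int_0^t(S(Dv_n),De)\,ds\le\tfrac12\|v_0^n-U(0)\|^2+\int_0^t(f_n-\mathcal E(U),e)-([\nabla U]e,e)\,ds .
$$
By (2.1) and Young's inequality, $(S(Dv_n),DU)\le\frac12(S(Dv_n),Dv_n)+C$. Since $e(t)\in H$, it follows that
$$
\|e(t)\|^2+\mathcal D_n(t)\le\|v_0^n-U(0)\|^2+2g_n\sup_{[0,T]}\|e\|+2L\int_0^t\|e\|^2\,ds+C\nu_n .\tag{4.3}
$$
Gronwall's and Young's inequalities give the assertion.

*ad (b).* Let $U^k$ be the Brezzi–Douglas–Marini interpolant of $U(t^k)$. It belongs to $V_h$ and satisfies (cf. [4, Chapter 2])
$$
\|U^k-U(t^k)\|_\infty+h\|\nabla_h(U^k-U(t^k))\|_\infty\le Ch^2 .
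$$
Hence $\|U^k\|_h\le C$. Moreover, the discrete trace inequality yields
$$
\big|b_h(w,U^k,z)-([\nabla U(t^k)]w,z)\big|\le Ch\,\|w\|\,\|z\|\quad\text{for all }w,z\in V_h .
$$
Since the interpolation is linear, $\tau^{-1}(U^k-U^{k-1})$ differs from $\partial_tU(t^k)$ by at most $C(h+\tau)$.

Test (4.2) with $e^k:=v^k-U^k$. We have
$$
b_h(v^k,v^k,e^k)=b_h(e^k,U^k,e^k)+b_h(U^k,U^k,e^k),
$$
and (4.1) gives $\langle S_hv^k,U^k\rangle\le\frac12\langle S_hv^k,v^k\rangle+C$. For small $h$, therefore,
$$
\begin{aligned}
\|e^k\|^2-\|e^{k-1}\|^2+\tau\nu_n\langle S_hv^k,v^k\rangle
&\le2L\tau\|e^k\|^2+C\tau\nu_n\\
&\quad+2\Big(\int_{t^{k-1}}^{t^k}\|P(f_n-\mathcal E(U))\|\,ds+C\tau(h+\tau)\Big)\|e^k\| .
\end{aligned}
$$
Also $\|e^0\|\le\|v_0^n-U(0)\|+Ch^2$. Summation gives the discrete form of (4.3), with $g_n+C(h+\tau)$ in place of $g_n$. For $\tau\le1/(4L)$ the discrete Gronwall inequality applies, with a constant that depends only on $LT$. ∎

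### 4.3. The inviscid limit

We can now prove the main result. A set is *residual* if it contains a countable intersection of dense open sets. By Baire's theorem, a residual subset of a complete metric space is dense.

**Theorem 4.4** (Generic inviscid limit and convergence of (4.2)). *Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, let $T<\infty$, and let $1\le q<\infty$. Let $\mathfrak X$ be one of the spaces*
$$
H\times L^q(I,L^2(\Omega)^d),\qquad\{v_0\}\times L^q(I,L^2(\Omega)^d)\ \text{ with }v_0\in\mathcal V .
$$
*There is a residual set $\mathcal G\subset\mathfrak X$, independent of $p$, $S$ and the discretization, such that the following holds for all $(v_0,f)\in\mathcal G$.*

(i) *(Well-posedness.) The Euler equations have exactly one admissible solution $v$. It belongs to $C([0,T],H)$ and satisfies (2.3) with equality.*

(ii) *(Inviscid limit.) If $v_n$ are any Leray–Hopf solutions of (1.1) with viscosities $\nu_n\to0$, then*
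$$
\sup_{t\in[0,T]}\|v_n(t)-v(t)\|\to0,\qquad\nu_n\int_0^T\|Dv_n\|_p^p\,dt\to0 .
$$

(iii) *(Strong convergence of the scheme.) If $v_n$ are any solutions of Algorithm 4.1 with $\nu_n,h_n,\tau_n\to0$, then*
$$
\sup_{t\in[0,T]}\|v_n(t)-v(t)\|\to0,\qquad\nu_n\int_0^T\|v_n\|_{h_n}^p\,dt\to0 .
$$

(iv) *(Strong solutions.) Let $d=3$, $\partial\Omega\in C^2$ and $q\ge2$, and let $\mathfrak X$ be the second space. Consider the Navier–Stokes equations, that is, $S(A)=2A$. The set of $\nu>0$ for which they have a solution in $W^{1,2}(I,H)\cap L^2(I,W^{2,2}\cap W_0^{1,2})$ is open and accumulates at zero. For these $\nu$ the Leray–Hopf solution is unique.*

*Assertions (ii) and (iii) remain true for data $(v_0^n,f_n)\to(v_0,f)$ in $H\times L^1(I,L^2)$.*

*Proof.* For $k\in\mathbb N$ let
$$
\mathcal G_k:=\bigcup_{U\in\mathcal U}\big\{(v_0,f)\in\mathfrak X\ \big|\ C_U\,d_U(v_0,f)<1/k\big\}.
$$
This set is open. It contains every pair $\big(U(0),\,f+P(\mathcal E(U)-f)\big)$ that lies in $\mathfrak X$. By Theorem 3.7 and the density of $\mathcal V$ in $H$, it is therefore dense.

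Let $(v_0,f)\in\bigcap_k\mathcal G_k$, and choose $U_k\in\mathcal U$ with $C_{U_k}d_{U_k}(v_0,f)<1/k$. By Proposition 4.3, every approximating sequence satisfies
$$
\limsup_{n\to\infty}\Big(\sup_t\|v_n-U_k\|^2+|\mathcal D_n(T)|\Big)\le k^{-2}\quad\text{for all }k .\tag{4.4}
$$

*ad (i).* The field $U_n$ is an admissible solution with $\nu=0$ and data $\big(U_n(0),\,f+P(\mathcal E(U_n)-f)\big)$. These data converge to $(v_0,f)$ in $H\times L^1(I,L^2)$. So $(U_n)$ is itself an approximating sequence, and (4.4) shows that it is Cauchy in $C([0,T],H)$.

Let $v$ be its limit. Strong convergence allows us to pass to the limit in (2.2) and in the energy equality. Moreover, $\sup_t\|v-U_k\|\le1/k$. By (4.4), every approximating sequence converges to $v$ uniformly in $L^2$, and $\mathcal D_n(T)\to0$. Any admissible Euler solution forms a constant approximating sequence, and thus equals $v$.

*ad (ii) and (iii).* The convergence of the velocities has just been shown. The statements on the dissipation follow from $\mathcal D_n(T)\to0$ and the lower bounds in (2.1) and (4.1).

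*ad (iv).* Consider the affine space of functions in the stated class with initial value $v_0$. The map $(v,\nu)\mapsto P(\mathcal E(v)-\nu\Delta v)$ into $L^2(I,H)$ is smooth. For $\nu>0$, its derivative in $v$ is an isomorphism, by the $L^2$-theory of the linearized Navier–Stokes equations (cf. [11, 26]). By the implicit function theorem, the set of pairs $(f,\nu)$ with a strong solution is open.

Let $\mathcal H_k$ be the set of data in $\mathfrak X$ that have a strong solution for some $\nu\in(0,1/k)$. It is open. Given $f$, take $U$ from Theorem 3.7. For every $\nu$, the field $U$ is a strong solution for the force $f+P(\mathcal E(U)-f)-\nu\Delta U$. This force is close to $f$ when $\nu$ is small, so $\mathcal H_k$ is dense. Uniqueness follows from Serrin's weak–strong uniqueness theorem (cf. [26, Section V.1.5]).

We take $\mathcal G:=\bigcap_k\mathcal G_k$, intersected with $\bigcap_k\mathcal H_k$ in the situation of (iv). ∎

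**Remark 4.5.** For $\mathfrak X=H\times L^q(I,L^2)$, an exceptional set cannot be avoided in (i), since some data have infinitely many admissible solutions [9]. In bounded domains this can be caused by the boundary alone [3]. The proof gives no rate of convergence, and no criterion for deciding whether a given force belongs to $\mathcal G$.

## References

[1] A. A. Agrachev, A. V. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech. 7 (2005).

[2] L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.

[3] C. Bardos, L. Székelyhidi Jr., E. Wiedemann, *Non-uniqueness for the Euler equations: the effect of the boundary*, Russian Math. Surveys 69 (2014).

[4] D. Boffi, F. Brezzi, M. Fortin, *Mixed Finite Element Methods and Applications*, Springer, 2013.

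[5] Y. Brenier, *A homogenized model for vortex sheets*, Arch. Ration. Mech. Anal. 138 (1997).

[6] E. Bruè, C. De Lellis, *Anomalous dissipation for the forced 3D Navier–Stokes equations*, Comm. Math. Phys. 400 (2023).

[7] S. Cao, Z. Chi, P. Nie, *Density of forces producing Navier–Stokes blowup*, arXiv:2609.10262.

[8] P. G. Ciarlet, *Linear and Nonlinear Functional Analysis with Applications*, SIAM, 2013.

[9] C. De Lellis, L. Székelyhidi Jr., *On admissibility criteria for weak solutions of the Euler equations*, Arch. Ration. Mech. Anal. 195 (2010).

[10] D. A. Di Pietro, A. Ern, *Mathematical Aspects of Discontinuous Galerkin Methods*, Springer, 2012.

[11] A. V. Fursikov, *Optimal Control of Distributed Systems. Theory and Applications*, Amer. Math. Soc., 2000.

[12] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

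[13] L. Galeati, *The 2D Euler equations are well-posed for generic initial data in $L^2$*, arXiv:2604.14100.

[14] E. Grenier, T. T. Nguyen, *$L^\infty$ instability of Prandtl layers*, Ann. PDE 5 (2019).

[15] J. Guzmán, C.-W. Shu, F. A. Sequeira, *H(div) conforming and DG methods for incompressible Euler's equations*, IMA J. Numer. Anal. 37 (2017).

[16] A. Kaltenbach, M. Růžička, *Analysis of a fully-discrete, non-conforming approximation of evolution equations and applications*, Math. Models Methods Appl. Sci. 33 (2023).

[17] T. Kato, *Remarks on zero viscosity limit for nonstationary Navier–Stokes flows with boundary*, in: Seminar on Nonlinear Partial Differential Equations, Springer, 1984.

[18] I. Kukavica, V. Vicol, F. Wang, *The inviscid limit for the Navier–Stokes equations with data analytic only near the boundary*, Arch. Ration. Mech. Anal. 237 (2020).

[19] P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 1*, Oxford University Press, 1996.

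[20] M. C. Lopes Filho, A. L. Mazzucato, H. J. Nussenzveig Lopes, M. Taylor, *Vanishing viscosity limits and boundary layers for circularly symmetric 2D flows*, Bull. Braz. Math. Soc. 39 (2008).

[21] Y. Maekawa, *On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane*, Comm. Pure Appl. Math. 67 (2014).

[22] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954).

[23] M. Sammartino, R. E. Caflisch, *Zero viscosity limit for analytic solutions of the Navier–Stokes equation on a half-space I, II*, Comm. Math. Phys. 192 (1998).

[24] P. W. Schroeder, G. Lube, *Divergence-free H(div)-FEM for time-dependent incompressible flows with applications to high Reynolds number vortex dynamics*, J. Sci. Comput. 75 (2018).

[25] A. Shnirelman, *On the $L^2$-stability and $L^2$ controllability of steady flows of an ideal incompressible fluid*, arXiv:math/0003233.

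[26] H. Sohr, *The Navier–Stokes Equations. An Elementary Functional Analytic Approach*, Birkhäuser, 2001.

[27] H. Sohr, W. von Wahl, *Generic solvability of the equations of Navier–Stokes*, Hiroshima Math. J. 17 (1987).

[28] F. Zheng, *Finite-time blowup of the Euler equation without forcing*, arXiv:2610.02509.
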